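\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\title{On the Removability of Weierstrass Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

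\begin{document}

\begin{abstract}
We prove that the graph of a Weierstrass function with integer base is conformally removable if and only if its H\"older exponent is at least $2/3$, and we find the corresponding threshold for every Sobolev space $W^{1,p}$ with $p<\infty$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{removability problem} has a conformal version and a Sobolev version. The first asks for which compact sets $E\subset\mathbb{C}$ every homeomorphism of the plane that is conformal off $E$ is conformal everywhere. The second asks when every continuous function of class $W^{1,p}$ off $E$ belongs to $W^{1,p}(\R^2)$. For both versions, sets of $\sigma$-finite length are removable and sets of positive area are not, while dimension does not decide the matter in between. See M. Younsi's survey \cite{Yo} for the history.

Graphs of continuous functions are a basic test case. R. Kaufman \cite{Ka1}, \cite{Ka2} built conformally non-removable $\alpha$-H\"older graphs for every $\alpha<1/2$. Using a criterion of P. Jones and S. Smirnov \cite{JS}, N. Tecu \cite{Te} showed that all $\alpha$-H\"older graphs are $W^{1,p}$-removable for $\alpha>p/(2p-1)$, and he built non-removable ones for smaller $\alpha$. C. Doherty and J. Miller \cite{DM} proved that the Brownian graph is $W^{1,p}$-removable only for $p=\infty$. Recently H. Liu \cite{Li} showed that it is not conformally removable, and identified $2/3$ as the threshold for the conformal removability of all H\"older graphs.

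These non-removable graphs are either random or designed for the purpose, and the results leave the classical examples undecided. Let $b\geq2$ be an integer, let $1/b<\lambda<1$, and let $\phi\colon\R\to\R$ be real analytic and $1$-periodic. The \emph{Weierstrass function}
\begin{equation}\label{defW}
W(x)=\sum_{n=0}^\infty\lambda^n\phi(b^nx)
\end{equation}
is H\"older continuous with exponent $\alpha=-\log_b\lambda\in(0,1)$. For $\phi(x)=\cos2\pi x$ it is not Lipschitz \cite{Ha}. In general, H. Ren and W. Shen \cite{RS} proved that either $W$ is real analytic or its graph has Hausdorff dimension $2-\alpha$.

\begin{question}
For which parameters is the graph of $W$ removable?
\end{question}

As far as we know, no Weierstrass graph has previously been shown to be non-removable in either sense. We prove:

\begin{thm}\label{main}
Assume that the function $W$ in \eqref{defW} is not Lipschitz, and let $G$ be its graph over a non-degenerate compact interval.
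\begin{itemize}
\item[(i)] $G$ is conformally removable if and only if $\alpha\geq2/3$.
\item[(ii)] For $1\leq p<\infty$, $G$ is $W^{1,p}$-removable if and only if $\alpha\geq p/(2p-1)$.
\item[(iii)] $G$ is $W^{1,\infty}$-removable if $\alpha>1/2$, and it is not if $\alpha<1/2$.
\end{itemize}
\end{thm}

Our argument does not reach non-integer bases, and it does not decide the case $\alpha=1/2$ of (iii). The removable half of the theorem holds for all H\"older graphs and is essentially known; the new part is the non-removable half. It rests on the following criterion, whose hypothesis is explained in Definition \ref{regular}.

\begin{thm}\label{criterion}
Let $0<\alpha<1$, and let $f\colon[0,1]\to\R$ have regular local times of index $\alpha$. If $1\leq p\leq\infty$ and $\alpha(2-1/p)<1$, then every subarc of the graph of $f$ contains a totally disconnected compact set which is not $W^{1,p}$-removable.
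\end{thm}

To pass from Sobolev functions to conformal maps we quote a recent result. We need it only for (i) in the range $1/2\leq\alpha<2/3$, see Remark \ref{direct}, and for the conformal statement in Corollary \ref{fbm}.

\begin{thm}[{\cite[Theorem 5.1]{OA}, see also \cite{Nt}}]\label{OAthm}
If a totally disconnected compact set in the plane is conformally removable, then it is $W^{1,2}$-removable.
\end{thm}

The criterion also applies to random functions. For $H=1/2$, the next statement is contained in \cite{DM} and \cite{Li}.

\begin{cor}\label{fbm}
Let $1\leq p\leq\infty$. Almost surely, the graph over $[0,1]$ of fractional Brownian motion with Hurst index $H$ is $W^{1,p}$-removable if $H(2-1/p)>1$, and is not if $H(2-1/p)<1$. It is conformally removable if $H>2/3$, and is not if $H<2/3$.
\end{cor}

We prove Theorem \ref{criterion} in \S3. As in \cite{Ka1}, \cite{Te} and \cite{DM}, we look for a function which increases along horizontal lines only at points of the graph. Local time was used to give the Brownian graph a product-like structure by I. Binder, H. Hakobyan and W.-B. Li \cite{BHL}.

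The longer task, carried out in \S4, is to check the hypothesis for $W$. Information about almost every level set is not enough for our construction, which has to carry mass at every height in an interval. Upper bounds for all level sets are given in the preprint \cite{Pre1}, and continuous occupation densities for certain ranges of parameters in \cite{Pre2}. We need all parameters and do not use these papers. Our proof is a cancellation argument in the spirit of D. Dolgopyat \cite{Do}, and its only input about $W$ is a separation theorem from \cite{RS}.

\section{Definitions, and the removable case}

\begin{definition}[Removability]
A compact set $E\subset\R^2=\mathbb{C}$ is \emph{$W^{1,p}$-removable} if every continuous function on $\R^2$ which lies in $W^{1,p}(\R^2\setminus E)$ lies in $W^{1,p}(\R^2)$. It is \emph{conformally removable} if every homeomorphism of $\mathbb{C}$ which is conformal off $E$ is affine.
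\end{definition}

Both properties pass to compact subsets, and the first is preserved by bi-Lipschitz maps of the plane. A $W^{1,2}$-removable set $E$ of zero area is conformally removable. Indeed, a homeomorphism conformal off $E$ has locally finite Dirichlet integral by the area formula, so it lies in $W^{1,2}_{\mathrm{loc}}(\R^2)$, and Weyl's lemma applies.

\begin{definition}[Regular local times]\label{regular}
Fix an integer $b\geq2$. A continuous function $f\colon[0,1]\to\R$ has \emph{regular local times of index $\alpha$} if there is $\vartheta\in(0,1]$ with the following property. For every closed $b$-adic interval $I\subset[0,1]$, the image under $f$ of Lebesgue measure on $I$ has a continuous density $L_I$, and for every $\varepsilon>0$,
\begin{equation}\label{reg}
\diam f(I)\leq C_\varepsilon|I|^{\alpha-\varepsilon},\qquad
|L_I(y)-L_I(y')|\leq C_\varepsilon|I|^{1-\alpha-\varepsilon}\left(\frac{|y-y'|}{|I|^\alpha}\right)^{\vartheta},
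\end{equation}
where $C_\varepsilon$ does not depend on $I,y,y'$.
\end{definition}

We write $A\lesssim B$ for $A\leq CB$. Since $L_I$ vanishes outside $f(I)$, the bounds \eqref{reg} give
\begin{equation}\label{supL}
\sup L_I\lesssim_\varepsilon|I|^{1-\alpha-2\varepsilon}.
\end{equation}

With strict inequality, the next proposition is in \cite{Te}, and the endpoint for $p=2$ is recorded in \cite{Li}. We include a proof that covers all the endpoints.

\begin{proposition}\label{removable}
Let $0<\alpha<1$. The graph $G$ of an $\alpha$-H\"older function on a compact interval is $W^{1,p}$-removable if $p<\infty$ and $\alpha(2-1/p)\geq1$, or if $p=\infty$ and $\alpha>1/2$.
\end{proposition}

\begin{proof}
We may assume that the interval is $[0,1]$. Extend the function $f$ to $\R$ with H\"older constant $M\geq1$. Let $u$ be continuous with $u\in W^{1,p}(\R^2\setminus G)$, let $(u_1,u_2)$ be its gradient off $G$, and put $\rho=|(u_1,u_2)|$. Each vertical line meets $G$ at most once, so $u$ is locally absolutely continuous on almost every vertical line. Hence $\partial_yu=u_2$ in the sense of distributions on $\R^2$.

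For $0<\ell<1$, put $h=M\ell^\alpha\geq\ell$ and
\[
D(x,y)=u(x+\ell,y)-u(x,y)-\int_0^\ell u_1(x+s,y)\,ds.
\]
Then $D=0$ almost everywhere outside $Q=\{|x|\leq1,\ |y-f(x)|\leq h\}$, because there the segment from $(x,y)$ to $(x+\ell,y)$ misses $G$. For $(x,y)\in Q$ and $3h\leq t\leq4h$ we have $(x,y+t)\notin Q$. Thus, for almost all such $(x,y,t)$,
\begin{align*}
|D(x,y)|=|D(x,y)-D(x,y+t)|&\leq\int_0^{4h}\big(\rho(x,y+s)+\rho(x+\ell,y+s)\big)\,ds\\
&\quad+\int_0^\ell\big(\rho(x+s,y)+\rho(x+s,y+t)\big)\,ds.
\end{align*}
All the points involved lie in $Q'=\{|x|\leq2,\ |y-f(x)|\leq6h\}$, which has area $24h$. Averaging over $t$ and integrating over $Q$ gives
\[
\ell^{-1}\|D\|_{L^1}\lesssim\ell^{-1}h\int_{Q'}\rho\lesssim\ell^{\alpha(2-1/p)-1}\|\rho\|_{L^p(Q')}.
\]
Under either hypothesis, the right side tends to zero with $\ell$. Since $\ell^{-1}D\to\partial_xu-u_1$ as distributions, we get $\partial_xu=u_1$.
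\end{proof}

\section{The non-removable case}

In this section we prove Theorem \ref{criterion}. Let $\sigma\in(0,1)$ be a small number, to be fixed at the end, and put
\[
\kappa=\sigma(1-\alpha)/2,\qquad\varepsilon=\sigma\kappa/10.
\]
Let $n_0$ be a large integer, and set
\[
n_{k+1}=\lceil(1+\sigma)n_k\rceil,\qquad r_k=b^{-n_k},\qquad\Lambda_k=r_k^{1-2\alpha-3\kappa/\vartheta}.
\]

\begin{definition}[The Cantor set]
Let $\calI_0=\{I_0\}$, where $I_0$ is any $b$-adic interval of length $r_0$ below the given subarc. The \emph{children} of $I\in\calI_k$ are its $b$-adic subintervals of length $r_{k+1}$, except for the leftmost one. They form $\calI_{k+1}$. Put
\[
U_k=\bigcup_{I\in\calI_k}I\times f(I),\qquad F=\bigcap_{k\geq0}U_k.
\]
\end{definition}

The set $F$ is a compact subset of the graph. It is totally disconnected, since its projection to the $x$-axis contains no interval. By \eqref{reg}, the area of $U_k$ is $\lesssim r_k^{\alpha-\varepsilon}$.

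The densities $L_I$ are additive, but they are not Lipschitz. We give up additivity in order to gain smoothness.

\begin{lemma}\label{capacities}
If $n_0$ is large, there are $\Lambda_k$-Lipschitz functions $g_I$, $I\in\calI_k$, such that $0\leq g_I\leq L_I$, $g_{I_0}\not\equiv0$, and
\begin{equation}\label{subadd}
g_I\leq\sum_{J\text{ child of }I}g_J.
\end{equation}
\end{lemma}

\begin{proof}
Put $h_k=r_k^{1-\alpha+\kappa}$, and for $I\in\calI_k$ define
\[
g_I(y)=\Big(\inf_{y'\in\R}\big[L_I(y')+\Lambda_k|y-y'|\big]-h_k\Big)_+.
\]
This function is $\Lambda_k$-Lipschitz. If $|y-y'|\leq r_k^{\alpha+2\kappa/\vartheta}$, then $L_I(y')\geq L_I(y)-h_k$ by \eqref{reg}. Otherwise $\Lambda_k|y-y'|\geq r_k^{1-\alpha-\kappa/\vartheta}\geq\sup L_I$ by \eqref{supL}. In both steps the constants are absorbed by taking $n_0$ large. Therefore
\begin{equation}\label{sandwich}
(L_I-2h_k)_+\leq g_I\leq(L_I-h_k)_+.
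\end{equation}
The function $L_{I_0}$ has integral $r_0$ and is supported on $f(I_0)$. So its maximum is $\gtrsim r_0^{1-\alpha+\varepsilon}$, which exceeds $2h_0$, and $g_{I_0}\not\equiv0$.

To prove \eqref{subadd}, fix $y$, and let $N$ be the number of children $J$ with $L_J(y)>0$. On such a child, $|f-y|\lesssim r_{k+1}^{\alpha-\varepsilon}$. Hence $Nr_{k+1}\lesssim r_{k+1}^{\alpha-\varepsilon}\sup L_I$, and
\[
Nh_{k+1}\lesssim r_{k+1}^{\kappa-\varepsilon}r_k^{1-\alpha-2\varepsilon}\leq r_k^{\sigma\kappa-4\varepsilon}h_k.
\]
The discarded subinterval $J_*$ satisfies
\[
L_{J_*}(y)\lesssim r_{k+1}^{1-\alpha-2\varepsilon}\leq r_k^{\kappa-4\varepsilon}h_k.
\]
Both exponents are positive. So, for large $n_0$, \eqref{sandwich} gives
\[
\sum_Jg_J(y)\geq L_I(y)-L_{J_*}(y)-2Nh_{k+1}\geq L_I(y)-h_k.
\]
The left side is also non-negative, and \eqref{subadd} follows.
\end{proof}

\begin{lemma}\label{flow}
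There are continuous functions $u_I\colon\R^2\to\R$, $I\in\bigcup_k\calI_k$, which are non-decreasing in $x$ and satisfy
\begin{gather}
u_I(x,y)=0\text{ for }x\leq\min I,\qquad u_I(x,y)=g_I(y)\text{ for }x\geq\max I,\label{bdry}\\
u_I(x,y)=\min\Big\{g_I(y),\sum_{J\text{ child of }I}u_J(x,y)\Big\}.\label{recursion}
\end{gather}
\end{lemma}

\begin{proof}
Fix $m$. For $I\in\calI_m$, define $u_I^m$ by \eqref{bdry} and by linear interpolation in $x$ over $I$. For the earlier generations, define $u_I^m$ by \eqref{recursion}. These functions are continuous and non-decreasing in $x$, and they satisfy \eqref{bdry} because of \eqref{subadd}.

Let $m'>m$ and $I\in\calI_m$. Then $u_I^m$ and $u_I^{m'}$ differ by at most $\sup g_I\lesssim r_m^{1-\alpha-2\varepsilon}$, and only when $x$ is interior to $I$. A given $x$ is interior to at most one interval of $\calI_m$, so \eqref{recursion} transfers the same bound to the earlier generations. Hence $u_I^m$ converges uniformly as $m\to\infty$, and the limits are the required functions.
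\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Put $u=u_{I_0}$, and consider a point $(x,y)\notin U_m$. Near this point, each $u_I$ with $I\in\calI_m$ coincides with $0$ or with $g_I$. This follows from \eqref{bdry} if $x\notin I$. If $x\in I$, then $y\notin f(I)$, so $0\leq u_I\leq g_I=0$ nearby. By \eqref{recursion}, $u$ is therefore a Lipschitz function of $y$ alone near $(x,y)$.

To bound its derivative, apply \eqref{recursion} along the chain of intervals containing $x$ in their interior. An interval of $\calI_{k-1}$ has at most $r_{k-1}/r_k\leq br_k^{-\sigma}$ children $J$, and for all but one of them $u_J(x,\cdot)$ equals $0$ or $g_J$. So the local Lipschitz constant is $\lesssim\sum_{k\leq m}r_k^{-\sigma}\Lambda_k$. Since the sets $U_k$ decrease to $F$, we conclude that $u$ is locally Lipschitz off $F$, and almost everywhere
\[
\partial_xu=0,\qquad|\partial_yu|\lesssim r_0^{-\sigma}\Lambda_0+\sum_{k\geq1}r_k^{-\sigma}\Lambda_k\mathbf{1}_{U_{k-1}}.
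\]
We have $r_{k-1}\lesssim r_k^{1/(1+\sigma)}$. Thus the $k$th term of the sum has $L^p$ norm $\lesssim r_k^{s}$, where
\[
s=1-2\alpha-\frac{3\kappa}{\vartheta}-\sigma+\frac{\alpha-\varepsilon}{(1+\sigma)p}.
\]
As $\sigma\to0$, $s$ tends to $1-\alpha(2-1/p)>0$. Fix $\sigma$ so that $s>0$. Then the sum converges in $L^p$.

Let $\zeta$ be a smooth compactly supported function equal to one near the rectangle $I_0\times f(I_0)$. Then $\zeta u$ is continuous and lies in $W^{1,p}(\R^2\setminus F)$. Suppose that it lies in $W^{1,p}(\R^2)$. As $F$ has zero area, $u$ is then constant on almost every horizontal segment of the rectangle. This contradicts \eqref{bdry}, because $g_{I_0}>0$ on an interval.
\end{proof}

\begin{remark}\label{direct}
If $\alpha<1/2$, we may take $p=\infty$ and finish as in \cite{Te}. The map $(x,y)\mapsto(x+u(x,y),y)$ is a homeomorphism of the plane. Off $F$ it is locally a shear with uniformly bounded Lipschitz constant, but it fails to be absolutely continuous on a positive measure set of horizontal lines. So it is quasiconformal off $F$, and not on the plane. By the measurable Riemann mapping theorem, $F$ is not conformally removable, and neither is its image under a bi-Lipschitz map of the plane.
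\end{remark}

\begin{proof}[Proof of Corollary \ref{fbm}]
The paths $B$ are $\alpha$-H\"older for every $\alpha<H$. This gives the removable cases, by Proposition \ref{removable}, as well as the first bound in \eqref{reg} with index $H$.

For some $\vartheta>0$ and all even $m$, the local time $L=L_{[0,1]}$ satisfies
\[
\E|L(y)-L(y')|^m\leq C_m|y-y'|^{2m\vartheta},\qquad y,y'\in\R,
\]
see \cite{Be} and \cite[\S\S25--26]{GH}. By Kolmogorov's continuity theorem, the $\vartheta$-H\"older seminorms of $L$ on the intervals $[j,j+2]$ have moments of all orders, bounded uniformly in $j$. They vanish unless $\sup|B|\geq|j|-2$, so the seminorm on $\R$ also has all moments. By self-similarity and stationarity of increments, the best constant in the second bound of \eqref{reg}, taken with $\varepsilon=0$, has this same law for every dyadic interval $I$. The Borel--Cantelli lemma now gives \eqref{reg} for every $\varepsilon>0$. Apply Theorems \ref{criterion} and \ref{OAthm}.
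\end{proof}

\section{The local times of Weierstrass functions}

From now on, $W$ is as in Theorem \ref{main}, and $\gamma=(b\lambda)^{-1}=b^{\alpha-1}<1$.

\begin{definition}[Words and pasts]
For a word $w=w_1\ldots w_k$ in the alphabet $\{0,\ldots,b-1\}$, put $|w|=k$, $x_w=\sum w_ib^{-i}$ and $I_w=[x_w,x_w+b^{-k}]$. Let $w|j$ denote its first $j$ letters. A \emph{past} is a left-infinite word $z=\ldots z_2z_1$. With $[z]_n=z_1+z_2b+\dots+z_nb^{n-1}$, define
\[
H_z(x)=\sum_{n\geq1}\lambda^{-n}\left[\phi\Big(\frac{x+[z]_n}{b^n}\Big)-\phi\Big(\frac{[z]_n}{b^n}\Big)\right],\qquad V_z=W-W(0)+H_z.
\]
\end{definition}

The functions $H_z$ are real analytic. For each $j\geq1$, the derivative $H_z^{(j)}(x)$ is bounded and jointly continuous in $(z,x)$. Let $K$ be the supremum of $|V_z(x)|$ over all $z$ and $x\in[0,1]$. The concatenation $zw$ is again a past, and
\begin{equation}\label{zoom}
V_z(x_w+b^{-k}x)=V_z(x_w)+\lambda^kV_{zw}(x),\qquad k=|w|.
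\end{equation}
For a single letter $i$, this follows from $W(\frac{x+i}{b})=\phi(\frac{x+i}{b})+\lambda W(x)$ and $[zi]_{n+1}=i+b[z]_n$. The general case follows by induction.

The functions $-H_z'$ are the functions $Y$ of \cite{RS}, so we can quote the following result.

\begin{thm}[{Ren and Shen, \cite[Theorem A]{RS}}]\label{RSthm}
If $W$ is not Lipschitz, then $H_z'\not\equiv H_{z'}'$ whenever $z\neq z'$.
\end{thm}

\begin{cor}\label{separation}
There are $R\in\mathbb{N}$ and $c_0>0$ such that, if the longest common ending of $z\neq z'$ has $q$ letters, then
\[
\max_{1\leq j\leq R}|(H_z-H_{z'})^{(j)}(x)|\geq c_0b^{-Rq},\qquad x\in[0,1].
\]
\end{cor}

\begin{proof}
The triples $(z,z',x)$ with $z_1\neq z_1'$ form a compact set. At each of them, some derivative of positive order is non-zero, by Theorem \ref{RSthm} and analyticity. Compactness gives the case $q=0$. For $|w|=q$, \eqref{zoom} yields
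\[
(H_{zw}-H_{z'w})^{(j)}(x)=\lambda^{-q}b^{-jq}(H_z-H_{z'})^{(j)}(x_w+b^{-q}x),
\]
which gives the general case.
\end{proof}

Let $\mu_z$ be the image under $V_z$ of Lebesgue measure on $[0,1]$. Our goal is:

\begin{proposition}\label{density}
The measures $\mu_z$ have H\"older continuous densities, with exponent and constant independent of $z$.
\end{proposition}

Define
\[
N_n=\sup_{z,y}\card\{w:|w|=n,\ |V_z(x_w)-y|\leq(K+1)\lambda^n\},\qquad
\beta=\limsup_{n\to\infty}\frac{\log(\gamma^nN_n)}{n}.
\]
By pigeonholing, $\beta\geq0$. By \eqref{zoom}, every interval of length $2\lambda^n$ has $\mu_z$-measure at most $N_nb^{-n}$.

Fix an even real Schwartz function $\chi$ whose Fourier transform is compactly supported and equals one near the origin. For any function $g$, write $g_n=\lambda^{-n}g(\lambda^{-n}\,\cdot)$, and put $\psi=\chi_1-\chi$.

\begin{lemma}\label{gain}
There is $\delta>0$ such that $\|\mu_z*\psi_n\|_\infty\lesssim e^{(\beta-\delta)n}$ for all $z$ and $n$.
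\end{lemma}

\begin{proof}[Proof of Proposition \ref{density}, given Lemma \ref{gain}]
Choose a Schwartz function $g\geq0$ with $\hat g\hat\chi=\hat g$ and $g\geq1$ on $[-2K-1,2K+1]$. Since $\mu_z*g_n=\mu_z*\chi_n*g_n$, we have
\[
\gamma^nN_n\leq\sup_z\|\mu_z*g_n\|_\infty\lesssim\sup_z\|\mu_z*\chi_n\|_\infty\lesssim1+\sum_{j<n}e^{(\beta-\delta)j}.
\]
Thus $\beta\leq\max\{0,\beta-\delta\}$, which means that $\beta=0$. So $\mu_z*\chi_n$ converges uniformly, with error $\lesssim e^{-\delta n}$, and the limit is a density of $\mu_z$. The function $\mu_z*\chi_n$ has Lipschitz constant $\lesssim\lambda^{-n}$ by Bernstein's inequality. The two bounds together give uniform H\"older continuity.
\end{proof}

It remains to prove Lemma \ref{gain}. The idea is as follows. If the lemma fails, the contributions of the subintervals of $I_w$ to $\mu_z*\psi_n(y)$ are almost perfectly in phase, for most relevant words $w$. This is so restrictive that the ending of such a word nearly determines its beginning. There are then too few words to account for the size of the sum.

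To measure phases, we use a Hilbert norm. Let $\calS$ be the space of real Schwartz functions with Fourier transform supported in $\operatorname{supp}\hat\psi$, a compact set which avoids the origin. Write $\tau_s\Phi=\Phi(\cdot+s)$ and
\[
\|\Phi\|^2=\int\Phi^2\omega\,dt,\qquad\omega(t)=(1+t^2/L^2)^{-3}.
\]

\begin{lemma}\label{hilbert}
One can fix $L\geq1$ and $s_0\in(0,1]$ so that, for all $\Phi\in\calS$,
\begin{itemize}
\item[(a)] $|\Phi(0)|\lesssim\|\Phi\|$, $\|\tau_s\Phi\|\leq(1+|s|)^3\|\Phi\|$ and $\|\tau_s\psi\|\lesssim(1+|s|)^{-3}$;
\item[(b)] $\|\tau_s\Phi-\tau_{s'}\Phi\|\lesssim|s-s'|\|\Phi\|$ for $|s|,|s'|\leq2$;
\item[(c)] $\dist(\tau_s\Phi,\R\Phi)\gtrsim|s|\|\Phi\|$ for $|s|\leq s_0$.
\end{itemize}
\end{lemma}

\begin{proof}
The inequality $\omega(t+s)\leq(1+|s|)^6\omega(t)$ gives the last two bounds in (a). It also shows that convolution with a fixed Schwartz function is bounded, uniformly in $L\geq1$. There are fixed Schwartz functions $k_0,k_1,k_2$ with $\Phi=\Phi*k_0$, $\Phi'=\Phi*k_1$ and $\Phi=\Phi'*k_2$. This gives the first bound in (a), and shows that $\|\Phi\|$, $\|\Phi'\|$ and $\|\Phi''\|$ are comparable, uniformly in $L$. Part (b) follows.

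Integration by parts and $|\omega'|\leq3\omega/L$ give $|\langle\Phi,\Phi'\rangle|\leq2\|\Phi\|^2/L$. For large $L$, we thus have $\dist(\Phi',\R\Phi)\gtrsim\|\Phi\|$. Now (c) follows from $\|\tau_s\Phi-\Phi-s\Phi'\|\lesssim s^2\|\Phi\|$.
\end{proof}

Below, constants implied by $\lesssim$ depend only on $b,\lambda,\phi$ and the choices made so far. We shall also choose, in this order, a small $\kappa>0$, a large integer $m$, a small $\eta>0$ together with a large integer $\ell\geq m$, and a small $\delta>0$. Terms $O(1)$ may depend on these parameters, and $n$ is large in terms of all of them.

Fix $z$ and $y$, and put
\[
\theta(x)=\lambda^{-n}(y-V_z(x)),\qquad\Phi(w)=\lambda^{-n}\int_{I_w}\tau_{\theta(x)}\psi\,dx\in\calS,\qquad a(w)=\|\Phi(w)\|.
\]
The value at zero of $\Phi(\emptyset)$ is $\mu_z*\psi_n(y)$. By Lemma \ref{hilbert}(a), it suffices to derive a contradiction from the assumption
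\begin{equation}\label{counter}
a(\emptyset)\geq e^{(\beta-\delta)n}.
\end{equation}
Let $\nu$ be the measure $\lambda^{-n}\|\tau_{\theta(x)}\psi\|\,dx$ on $[0,1]$. We have $\gamma^nN_n\leq e^{(\beta+\delta)n}$ for large $n$. Splitting according to $\lfloor\theta\rfloor$ and using Lemma \ref{hilbert}(a), we get
\begin{equation}\label{tails}
\nu\{|\theta|\geq T\}\lesssim e^{(\beta+\delta)n}(1+T)^{-2}\ \text{ for }T\geq0,\qquad\nu(I_w)\lesssim\gamma^n\ \text{ for }|w|=n.
\end{equation}

\begin{definition}[The random word]
Let $S_j(w)=\sum_{|v|=j}a(wv)$ and
\[
A(w)=\sum_{j\geq0}2^{-j-1}S_j(w).
\]
The sequence $S_j(w)$ is non-decreasing and bounded by $\nu(I_w)$. Hence, with $i$ ranging over letters,
\begin{equation}\label{Aprops}
a(w)\leq A(w)\leq\nu(I_w),\qquad\sum_iA(wi)=2A(w)-a(w)\in[A(w),2A(w)].
\end{equation}
Choose an infinite word $\mathbf{w}$ at random, one letter at a time: after $w$, pick $i$ with probability proportional to $A(wi)$. Write $\PP(w)$ for the probability that $\mathbf w$ starts with $w$, and $\PP(u\mid w)=\PP(wu)/\PP(w)$. We only condition on words with $\PP(w)>0$, or equivalently $A(w)>0$.
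\end{definition}

Put $c(w)=\log\big(\sum_iA(wi)/A(w)\big)\in[0,\log2]$. Then
\begin{equation}\label{Pformula}
\PP(u\mid w)=\frac{A(wu)}{A(w)}\exp\Big(-\sum_{0\leq j<|u|}c\big(w(u|j)\big)\Big)\leq\frac{A(wu)}{A(w)}.
\end{equation}
In particular, \eqref{counter} and \eqref{tails} give
\begin{equation}\label{atoms}
\PP(w)\lesssim\gamma^ne^{-(\beta-\delta)n},\qquad|w|=n.
\end{equation}

\begin{definition}[Good words]
Put $D=4R$. A word $w$ is \emph{aligned} if
\[
\sum_{|u|=\ell}A(wu)\leq(1+\eta)A(w).
\]
It is \emph{spread} if every set of $2D$ words of length $m$ has probability at most $1/2$ under $\PP(\cdot\mid w)$. For $|w|=n$, let $B(w)$ be the set of $0\leq k<n$ such that $w|k$ is not both aligned and spread. Finally,
\[
\calW=\{w:|w|=n,\ \PP(w)>0,\ |\theta(x_w)|\leq e^{2\delta n},\ \card B(w)\leq\kappa n\}.
\]
\end{definition}

\begin{lemma}\label{likely}
For every $\kappa>0$ there is $m$ such that, for any $\eta$ and $\ell$, we have $\PP(\calW)\geq1/2$ if $\delta$ is small enough and $n$ is large.
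\end{lemma}

\begin{proof}
If $|w|=n$, then $|\theta-\theta(x_w)|\leq K$ on $I_w$. By \eqref{counter}, \eqref{tails} and \eqref{Pformula}, the words with $|\theta(x_w)|>e^{2\delta n}$ have total probability $\lesssim e^{-2\delta n}$. So it suffices to prove that $\E\card B(\mathbf w|n)\leq\kappa n/4$.

We begin with alignment. Write $c_k=c(\mathbf w|k)$. By \eqref{Pformula},
\[
\E\exp\sum_{k<n}c_k=\frac{1}{A(\emptyset)}\sum_{|w|=n}A(w)\lesssim e^{2\delta n},
\]
so $\sum_{k<n}\E c_k\leq2\delta n+O(1)$ by Jensen's inequality. In the same way, for $|w|=k$,
\[
\frac{\sum_{|u|=\ell}A(wu)}{A(w)}-1=\E\big[e^{c_k+\dots+c_{k+\ell-1}}-1\mid w\big]\leq2^\ell\,\E[c_k+\dots+c_{k+\ell-1}\mid w].
\]
The left side is non-negative. So the expected number of $k<n$ with $\mathbf w|k$ not aligned is at most $\eta^{-1}2^\ell\ell\cdot2\delta n+O(1)$. This is below $\kappa n/8$ for small $\delta$.

We turn to spreading. Call a word $w$ of length $k$ \emph{near} if $|y-V_z(x_w)|\leq(K+1)\lambda^k$. If it is not near, then $|\theta|\geq\lambda^{k-n}$ on $I_w$. So $\mathbf w|k$ fails to be near with probability $\lesssim e^{2\delta n}\lambda^{2(n-k)}$, and the sum of these probabilities over $k\leq n+m$ is $\lesssim\delta n$.

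Let $\Lambda=\beta+\log(1/\gamma)>0$ and $\varepsilon_1=\kappa\Lambda/100$. Choose $m$ with
\[
\log N_m\leq(\Lambda+\varepsilon_1)m,\qquad\log(6D)\leq\varepsilon_1m.
\]
Given $w$, divide its continuations of length $m$ into three classes. The first consists of $2D$ words of total probability above $1/2$ if $w$ is not spread, and is empty otherwise. The second consists of the remaining $u$ with $wu$ near; by \eqref{zoom}, there are at most $N_m$ of them. The third class contains the rest.

Let $h_k$ be the Shannon entropy of $\mathbf w|k$. Let $q_k$ be the probability that $\mathbf w|k$ is not spread, and $p_k$ the probability that it is not near. Conditioning on $\mathbf w|k$ and then on the class gives
\[
h_{k+m}-h_k\leq\log(6D)+(1-q_k/2)\log N_m+p_{k+m}\,m\log b.
\]
On the other hand, \eqref{atoms} gives $h_n\geq(\Lambda-\delta)n-O(1)$, so
\[
\sum_{k<n}(h_{k+m}-h_k)\geq mh_n-O(1)\geq m(\Lambda-\delta)n-O(1).
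\]
Comparing the two estimates, we find that
\[
\frac\Lambda2\sum_{k<n}q_k\leq(2\varepsilon_1+C\delta)n+O(1).
\]
For small $\delta$, this gives $\sum_{k<n}q_k\leq\kappa n/8$.
\end{proof}

The next lemma says that two aligned words with similar phase functions have almost equal phase functions, up to a constant, at many points.

\begin{lemma}\label{rigid}
Let $\eta\leq1/16$, and let $w,w'$ be aligned words of length $k$, with $w$ spread. Suppose that
\[
\sigma(x)=\theta(x_{w'}+b^{-k}x)-\theta(x_w+b^{-k}x),\qquad x\in[0,1],
\]
is $s_0$-Lipschitz and bounded by $2$ in absolute value. Then there are $D+1$ points of $[0,1]$, pairwise at distance at least $b^{-m}$, on which $\sigma$ varies by $\lesssim\eta':=\sqrt\eta+b^{-\ell}$.
\end{lemma}

\begin{proof}
Here $u$ ranges over words of length $\ell$. Alignment and \eqref{Aprops} give
\begin{equation}\label{chain}
(1-\eta)A(w)\leq a(w)\leq\sum_ua(wu)\leq\sum_uA(wu)\leq(1+\eta)A(w).
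\end{equation}
Let $e=\Phi(w)/a(w)$. We have
\[
\|\Phi(wu)-a(wu)e\|^2=2a(wu)\big(a(wu)-\langle\Phi(wu),e\rangle\big),
\]
and $\sum_u\langle\Phi(wu),e\rangle=a(w)$. So the Cauchy--Schwarz inequality and \eqref{chain} give
\begin{equation}\label{parallel}
\sum_u\|\Phi(wu)-a(wu)e\|\lesssim\sqrt\eta\,A(w).
\end{equation}
Both \eqref{chain} and \eqref{parallel} also hold for $w'$, with $e'=\Phi(w')/a(w')$.

To compare the two words, fix $u$ and put
\[
X_j=\sum_{|v|=j}\tau_{\sigma(x_{uv})}\Phi(wuv).
\]
Then $X_0=\tau_{\sigma(x_u)}\Phi(wu)$, and $X_j\to\Phi(w'u)$ as $j\to\infty$. Lemma \ref{hilbert}(b) gives $\|X_{j+1}-X_j\|\lesssim b^{-\ell-j}S_{j+1}(wu)$. Summing over $j$, and using $b\geq2$, we obtain
\begin{equation}\label{shift}
\|\Phi(w'u)-\tau_{\sigma(x_u)}\Phi(wu)\|\lesssim b^{-\ell}A(wu).
\end{equation}
In particular, $A(w')\lesssim\sum_ua(w'u)\lesssim A(w)$. Combining \eqref{shift} with \eqref{parallel} for $w$ and for $w'$ yields
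\[
\sum_ua(wu)\dist(\tau_{\sigma(x_u)}e,\R e')\lesssim\eta'A(w).
\]

Let $U$ be the set of $u$ with $\dist(\tau_{\sigma(x_u)}e,\R e')\leq C\eta'$, where the constant $C$ is so large that $\sum_{u\notin U}a(wu)\leq A(w)/8$. By \eqref{chain}, the non-negative numbers $A(wu)-a(wu)$ sum to at most $2\eta A(w)$. Hence \eqref{Pformula} gives $\PP(U\mid w)\geq3/4$.

For $u,u'\in U$, the vectors $\tau_{\sigma(x_u)}e$ and $\tau_{\sigma(x_{u'})}e$ have norms comparable to one, and both make an angle $\lesssim\eta'$ with the line $\R e'$. The second is a translate of the first by at most $s_0$. So Lemma \ref{hilbert}(c) gives $|\sigma(x_u)-\sigma(x_{u'})|\lesssim\eta'$.

Since $w$ is spread, the words in $U$ have at least $2D+1$ distinct beginnings of length $m$. Among the corresponding intervals, $D+1$ are pairwise non-adjacent. Take one point $x_u$, $u\in U$, from each of them.
\end{proof}

We now show that the ending of a word in $\calW$ nearly determines the letters just before it.

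\begin{lemma}\label{decode}
Given $m$, let $\eta$ be small enough and $\ell$ large enough. Let $(1-\alpha)n/2\leq M<n$. Suppose that the words of $\calW'\subset\calW$ have the same last $M$ letters, the same set $B(w)=B$, and the same value of $\lfloor\theta(x_w)\rfloor$. Then $\calW'$ can be divided into at most $b^{D^2\kappa n}$ classes, in each of which the last $\min\{n,\lceil(1+\frac{\alpha}{4R})M\rceil\}$ letters agree.
\end{lemma}

\begin{proof}
Let $v$ be the common ending, and put $k_0=n-M$. For $w\in\calW'$, let $Z(w)$ be the past $z(w|k_0)$. Let $P_w$ be the Taylor polynomial of degree $D$, at $x_v$, of the function
\[
\lambda^{-M}\big(H_{Z(w)}-H_{Z(w)}(x_v)\big).
\]
On polynomials $P$ of degree at most $D$ which vanish at $x_v$, use the norms
\[
|P|_r=\max_{1\leq j\leq D}b^{-rj}|P^{(j)}(x_v)|/j!.
\]
They satisfy $|P|_r\leq b^D|P|_{r+1}$. Put $\rho=s_0/(2D^2)$ and $r_0=\lceil\alpha M/(2R)\rceil$.

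We claim that, for every $r\geq r_0$, the set $\calW'$ can be divided into classes such that
\begin{equation}\label{classes}
|P_{w'}-P_w|_r\leq b^{-D}\rho\quad\text{for }w,w'\text{ in the same class},
\end{equation}
and the number of classes is at most $b^{D^2\card\{k\in B:\,k\geq k_0+r\}}$. Since $|P_w|_r\lesssim b^{\alpha M-r}$, one class suffices for $r\geq\alpha M+O(1)$, and hence for $r\geq M$. We proceed by downward induction. Let $r_0\leq r<M$, and take a class for $r+1$. Its polynomials have mutual distances at most $\rho$ in the norm $|\cdot|_r$.

If $k=k_0+r$ belongs to $B$, divide the class into at most $b^{D^2}$ classes satisfying \eqref{classes}, by subdividing a cube in $\R^D$.

If $k\notin B$, we show that no division is needed. Take $w,w'$ in the class, and put $P=P_{w'}-P_w$ and $\tilde x=x_{v|r}+b^{-r}x$. By \eqref{zoom},
\[
\theta(x_{w|k}+b^{-k}x)=\theta(x_w)-\lambda^{-M}\big(V_{Z(w)}(\tilde x)-V_{Z(w)}(x_v)\big),
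\]
and likewise for $w'$. The function $W$ cancels in the difference. So the function $\sigma$ of Lemma \ref{rigid}, for the words $w|k$ and $w'|k$, is
\[
\sigma(x)=\theta(x_{w'})-\theta(x_w)-P(\tilde x)+\mathcal{E}(x),
\]
where, by Taylor's theorem and $D=4R$,
\[
\|\mathcal{E}\|_{C^1[0,1]}\lesssim\lambda^{-M}b^{-r(D+1)}\leq\lambda^M.
\]
The map $x\mapsto P(\tilde x)$ has Lipschitz constant at most $D^2\rho=s_0/2$, and it vanishes at a point of $[0,1]$. Also $|\theta(x_{w'})-\theta(x_w)|<1$. Thus Lemma \ref{rigid} applies. It shows that $P(\tilde x)$ varies by $\lesssim\eta'+\lambda^M$ on $D+1$ values of $x$ which are $b^{-m}$-separated. Lagrange interpolation gives
\[
|P|_r\lesssim b^{mD}(\eta'+\lambda^M).
\]
This is at most $b^{-D}\rho$ if $\eta$ is small, $\ell$ is large and $n$ is large. The claim is proved.

For $r=r_0$ we get at most $b^{D^2\kappa n}$ classes. For $w,w'$ in the same class, \eqref{classes} gives
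\[
\max_{1\leq j\leq R}|(H_{Z(w')}-H_{Z(w)})^{(j)}(x_v)|\lesssim\lambda^Mb^{Rr_0}\lesssim b^{-\alpha M/2}.
\]
By Corollary \ref{separation}, the pasts $Z(w)$ and $Z(w')$ agree in at least their last $\alpha M/(2R)-O(1)$ letters. For large $n$, this implies the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gain}]
Let $J$ be an integer with $(1+\frac{\alpha}{4R})^J(1-\alpha)/2\geq1$. Choose $\kappa$ so small that, for large $n$,
\[
b^{JD^2\kappa n}\sum_{i\leq\kappa n}\binom ni\leq b^{(1-\alpha)n/4}.
\]
Choose $m$ by Lemma \ref{likely}, and then $\eta$ and $\ell$ by Lemma \ref{decode}. Finally, choose $\delta$ as in Lemma \ref{likely}, with $e^{3\delta}\gamma^{1/4}<1$.

Assume \eqref{counter}. Sort the words of $\calW$ according to $\lfloor\theta(x_w)\rfloor$, the set $B(w)$, and the last $\lceil(1-\alpha)n/2\rceil$ letters. After at most $J$ applications of Lemma \ref{decode}, every class consists of a single word. Hence
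\[
\card\calW\lesssim e^{2\delta n}b^{3(1-\alpha)n/4}=e^{2\delta n}\gamma^{-3n/4}.
\]
Since $\beta\geq0$, \eqref{atoms} now gives $\PP(\calW)\lesssim(e^{3\delta}\gamma^{1/4})^n$. For large $n$, this contradicts Lemma \ref{likely}. The threshold for $n$ does not depend on $z$ or $y$, so the lemma follows.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
The removable cases follow from Proposition \ref{removable}, together with the fact that $W^{1,2}$-removable sets of zero area are conformally removable.

For the other cases, fix a past $z$, and let $\varrho_{z}$ denote the density of $\mu_z$. By \eqref{zoom}, for $I=I_w$ the function $V_z$ satisfies
\[
\diam V_z(I)\leq2K|I|^\alpha,\qquad L_I(y)=|I|^{1-\alpha}\varrho_{zw}\Big(\frac{y-V_z(x_w)}{|I|^\alpha}\Big).
\]
Proposition \ref{density} shows that $V_z$ has regular local times of index $\alpha$. The shear
\[
(x,y)\mapsto(x,y-H_z(x)+W(0))
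\]
is bi-Lipschitz on the plane, and takes the graph of $V_z$ to the graph of $W$. So, by Theorem \ref{criterion} and the periodicity of $W$, whenever $\alpha(2-1/p)<1$ the arc $G$ contains a totally disconnected compact set which is not $W^{1,p}$-removable. This proves (ii) and (iii). If $\alpha<2/3$, take $p=2$. By Theorem \ref{OAthm}, the resulting subset is not conformally removable, and hence neither is $G$. This proves (i).
\end{proof}

\section{Open problems}

\begin{itemize}
\item[(i)] Is the graph of $W$ removable for $W^{1,\infty}$ when $\alpha=1/2$? The Brownian graph is, by \cite{DM}.
\item[(ii)] Does Theorem \ref{main} hold for non-integer $b$, or for the Takagi functions, where $\phi(x)=\dist(x,\mathbb{Z})$? By Theorem \ref{criterion}, it would be enough to extend the local time estimates of \S4.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{Be} \textsc{S. M. Berman}: \emph{Local nondeterminism and local times of Gaussian processes}, Indiana Univ. Math. J. \textbf{23} (1973), pp. 69--94
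\bibitem{BHL} \textsc{I. Binder, H. Hakobyan and W.-B. Li}: \emph{Conformal dimension of the Brownian graph}, Duke Math. J. \textbf{174} (2025), arXiv:2309.02350
\bibitem{DM} \textsc{C. Doherty and J. Miller}: \emph{On the Sobolev removability of the graph of one-dimensional Brownian motion}, arXiv:2312.07270
\bibitem{Do} \textsc{D. Dolgopyat}: \emph{On decay of correlations in Anosov flows}, Ann. of Math. \textbf{147} (1998), pp. 357--390
\bibitem{GH} \textsc{D. Geman and J. Horowitz}: \emph{Occupation densities}, Ann. Probab. \textbf{8} (1980), pp. 1--67
\bibitem{Ha} \textsc{G. H. Hardy}: \emph{Weierstrass's non-differentiable function}, Trans. Amer. Math. Soc. \textbf{17} (1916), pp. 301--325
\bibitem{JS} \textsc{P. W. Jones and S. K. Smirnov}: \emph{Removability theorems for Sobolev functions and quasiconformal maps}, Ark. Mat. \textbf{38} (2000), pp. 263--279
\bibitem{Ka1} \textsc{R. Kaufman}: \emph{Fourier--Stieltjes coefficients and continuation of functions}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{9} (1984), pp. 27--31
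\bibitem{Ka2} \textsc{R. Kaufman}: \emph{Plane curves and removable sets}, Pacific J. Math. \textbf{125} (1986), pp. 409--413
\bibitem{Li} \textsc{H. Liu}: \emph{Conformal non-removability of the Brownian graph}, arXiv:2610.00798
\bibitem{Nt} \textsc{D. Ntalampekos}: \emph{CNED sets and Sobolev removability}, arXiv:2612.05424
\bibitem{OA} \textsc{OpenAI}: \emph{Removable boundaries and rigidity of circle domains}, preprint (2026), github.com/openai/math
\bibitem{RS} \textsc{H. Ren and W. Shen}: \emph{A dichotomy for the Weierstrass-type functions}, Invent. Math. \textbf{226} (2021), pp. 1057--1100
\bibitem{Te} \textsc{N. Tecu}: \emph{Removability of H\"older graphs for continuous Sobolev functions}, arXiv:1006.2152
\bibitem{Yo} \textsc{M. Younsi}: \emph{On removable sets for holomorphic functions}, EMS Surv. Math. Sci. \textbf{2} (2015), pp. 219--254
\bibitem{Pre1} \emph{Dimensions of graphs of Weierstrass-type functions}, preprint, arXiv:2612.29301
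\bibitem{Pre2} \emph{Assouad spectra and slices of Weierstrass and Takagi graphs}, preprint, arXiv:2612.32541
\end{thebibliography}
\end{document}
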